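\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,enumerate,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\s}[1]{\mathcal{#1}}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\step}[2]{\stackrel{\textnormal{#1}}{#2}}
\newcommand{\Rop}{\mathsf{R}^\dag}
\newcommand{\Rz}{\mathsf{R}^\dag(\bs{0},\bs{0},C)}
\newcommand{\Cs}{\mathsf{C}^*}
\newcommand{\Cz}{\mathsf{C}_0}
\newcommand{\val}{\mathsf{val}}
\newcommand{\sof}{\mathsf{val}_{\textnormal{sof}}}
\newcommand{\tv}{d_{\textnormal{TV}}}
\newcommand{\ind}[1]{\mathbf{1}\{#1\}}
\allowdisplaybreaks

\begin{document}

\title{The Two-User Rate-Distortion-Cache Function\\ Is Not Computable}
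\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper considers the optimal tradeoff between \emph{delivery rate}, \emph{cache capacity} and \emph{distortion} for a library of correlated discrete memoryless sources. For one user the tradeoff has a single-letter expression. Timo, Saeedi Bidokhti, Wigger and Geiger left open whether it has a single-letter, or any computable, expression for two users. We show that it does not. No algorithm approximates the optimal two-user delivery rate to within one bit, even if only one user has a cache and the library has ten sources. The same is true when both users are lossless and the library size is unrestricted. We deduce these results from a theorem about a fixed network: the optimal rate of lossless source coding with one encoder and five decoders with side information is not computable. It follows that the general entropy characterisation problem of Csisz\'ar and K\"orner has no computable solution. The main step shows that every near-optimal code for a suitable source determines permutations of the time slots with prescribed fixed-point statistics. We then apply the undecidability theorem of Bowen, Chapman, Lubotzky and Vidick.
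\end{abstract}

\section{Introduction}

\IEEEPARstart{T}{his} paper asks whether the information-theoretic limits of cache-aided communications can always be put in a form that one can evaluate. Two simple systems show what is at stake.

\emph{One user:} A server holds several correlated sources. It fills a user's cache, learns which source the user wants, and then sends a message. Timo, Saeedi Bidokhti, Wigger and Geiger~\cite{TSWG} showed that the smallest delivery rate is an optimisation over one auxiliary random variable on a bounded alphabet. That variable describes the common information that belongs in the cache, and a finite search finds the optimal rate to any accuracy.

\emph{Two users:} Now add a second user, who has no cache and who listens to the same message. Whatever is sent to the second user is side information for the first. The cache must therefore work well with several kinds of side information, without knowing which will arrive. Upper and lower bounds for this system were given in~\cite[Sec.~IX]{TSWG}, and they meet in some special cases. The existence of a single-letter, or otherwise computable, expression was left open.

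The gap between such bounds could mean that the right auxiliary variables have not been found, or that there are none. We will address the following questions.
\begin{itemize}
\item Can the optimal two-user delivery rate be computed from the distribution of the library?
\item Can any systematic method of proving converses be tight for every library?
\end{itemize}
Both answers are negative, and they remain so under the following restrictions.
\begin{itemize}
\item The sources are memoryless, with finite alphabets and rational probabilities. The link is noiseless.
\item The library has ten sources, and each user chooses among five of them.
\item The second user is lossless, and the first has $\{0,1\}$-valued distortion functions and target distortion zero.
\item The rate is only required to within one bit.
\end{itemize}
The cause is not special to caching. We show that the same failure occurs when one encoder serves five decoders, each of which knows one function of a memoryless source and wants another.

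Our paper is most related to~\cite{TSWG}, whose model we use without change. Other work on caching correlated or lossy sources includes Wang, Lim and Gastpar~\cite{WLG}, Hassanzadeh, Tulino, Llorca and Erkip~\cite{HTLE}, and Yang and G\"und\"uz~\cite{YG}. These papers give bounds, and exact results in particular cases. For independent files, the scheme of Maddah-Ali and Niesen~\cite{MN}, as refined by Yu, Maddah-Ali and Avestimehr, is within a factor of about two of optimal~\cite{YMA}. Our libraries are correlated, and our results do not bear on that gap.

Source coding for decoders with different side information goes back to Sgarro~\cite{Sgarro} and Heegard and Berger~\cite{HB}, and it includes index coding~\cite{BBJK}. Csisz\'ar and K\"orner~\cite{CK} made computable characterisations the goal for such networks. They reduced many of them to the \emph{entropy characterisation problem}, which they solved for two channels and left open in general; see also K\"orner~\cite{Korner}.

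Some negative results are known. Li~\cite{Li} showed that exact solvability of network coding problems is undecidable. K\"uhne and Yashfe~\cite{KY} and Yashfe~\cite{Yashfe} showed the same for membership in the entropic cone and in its closure. These results concern exact feasibility with an unbounded number of variables, and they do not exclude an algorithm that approximates an optimal rate. Elkouss and P\'erez-Garc\'ia~\cite{EP} did exclude such an algorithm, for channels with memory. We are not aware of an earlier result that does so for a fixed memoryless network.

Our source of hardness is the theorem of Bowen, Chapman, Lubotzky and Vidick~\cite{BCLV,BCV}, which refuted the Aldous--Lyons conjecture by strengthening $\mathsf{MIP}^*=\mathsf{RE}$~\cite{JNVWY}. It says that the best score of finite permutations in a test on their fixed points cannot be approximated. We use it as a black box. The idea of forcing algebraic structure through tight entropy constraints appears in~\cite{Li,KY,Yashfe}. Our contribution is a source for which nearly tight constraints force \emph{permutations of the time slots}, with an error bound that does not depend on the blocklength. The proof uses Marton's coupling inequality~\cite{Marton} and the Fourier analysis of H\aa stad's three-query test~\cite{Hastad}.

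\emph{Organisation:} Section~\ref{sec:setup} describes the problem, and Section~\ref{sec:result} states our results for caching. Section~\ref{sec:side} relates caching to the five-decoder network. Section~\ref{sec:perm} constructs the hard sources, and Section~\ref{sec:examples} gives two examples. The proofs are in the appendices.

\section{Problem Setup}\label{sec:setup}

Logarithms are to base two, $[n]=\{1,\dots,n\}$, $h$ is the binary entropy function, and $\tv$ is total variation distance. We often use $h(p)\le2\sqrt p$ and the following form of Fano's inequality. If an estimate $\hat A^n$ of $A^n\in\s A^n$ is wrong in an expected fraction at most $p\le1/2$ of the positions, then
\begin{equation}\label{eq:fano}
H(A^n|\hat A^n)\le n\big(h(p)+p\log|\s A|\big).
\end{equation}

\subsection{Source Model and Two-User RDC Codes}

The library $\bs X^n$ consists of $n$ independent and identically distributed (iid) copies of a tuple $\bs X=(X_1,\dots,X_L)$ on a finite alphabet $\s X$. User~1 requests an index $\ell_1\in\s L_1$ and user~2 requests $\ell_2\in\s L_2$, where $\s L_1,\s L_2\subseteq[L]$. A two-user \emph{rate-distortion-cache (RDC) code} of blocklength $n$ has the following parts.
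\begin{enumerate}[(i)]
\item A \emph{cache encoder} maps $\bs X^n$ to $Z\in\s M_{\text c}$, which is stored by user~1.
\item For each $(\ell_1,\ell_2)$, a \emph{delivery encoder} maps $\bs X^n$ to $M\in\s M$, which is sent to both users.
\item For each $(\ell_1,\ell_2)$, user~1 maps $(M,Z)$ to a reconstruction of $X_{\ell_1}^n$, and user~2 maps $M$ to a reconstruction of $X_{\ell_2}^n$.
\end{enumerate}
Each user has a bounded single-symbol distortion function for each source that it may request. The distortion of a reconstruction is the average over the $n$ time slots.

\subsection{Operational RDC Function}

\begin{definition}
A tuple $(R,\bs D,\bs\Delta,C)$ is \emph{achievable} if there is a sequence of codes with
\begin{equation*}
\limsup_{n\to\infty}\frac1n\log|\s M_{\textnormal c}|\le C
\quad\text{and}\quad
\limsup_{n\to\infty}\frac1n\log|\s M|\le R,
\end{equation*}
such that for every $(\ell_1,\ell_2)$ the expected distortions of users 1 and 2 are asymptotically at most $D_{\ell_1}$ and $\Delta_{\ell_2}$. The \emph{two-user RDC function} $\Rop(\bs D,\bs\Delta,C)$ is the infimum of the achievable $R$.
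\end{definition}

An \emph{instance} lists the alphabets, the sets $\s L_1$ and $\s L_2$, and rational values for the pmf of $\bs X$, the distortion functions and $(\bs D,\bs\Delta,C)$. An \emph{algorithm} is a Turing machine, with no limit on its running time.

\section{Result: The RDC Function for Two Users}\label{sec:result}

\begin{theorem}\label{thm:main}
No algorithm computes $\Rop(\bs D,\bs\Delta,C)$ to within one bit on every instance. This remains true for the instances in which $L=10$, $|\s L_1|=|\s L_2|=5$, $\bs D=\bs\Delta=\bs0$, user~1 has $\{0,1\}$-valued distortion functions, and user~2 has Hamming distortion functions.
\end{theorem}

If the library may grow, then both users can be taken to be lossless.

\begin{theorem}\label{thm:lossless}
No algorithm computes $\Rz$ to within one bit on every instance in which both users have Hamming distortion functions.
\end{theorem}

Achievable rates can be found by trying all codes, so the obstruction lies on the converse side.

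\begin{corollary}\label{cor:converse}
Consider the restricted instances of Theorem~\ref{thm:main}, or those of Theorem~\ref{thm:lossless}. Take any algorithm that, given such an instance, prints a sequence of valid lower bounds on $\Rz$. There is an instance on which all of these bounds fall short by at least one bit.
\end{corollary}

\begin{IEEEproof}
Theorems~\ref{thm:main} and~\ref{thm:lossless} and Corollary~\ref{cor:converse} are proved in Appendix~\ref{app:main}.
\end{IEEEproof}

\begin{remark}
Theorem~\ref{thm:main} excludes every single-letter or finite-letter expression that can be evaluated to a prescribed accuracy by a finite search. Corollary~\ref{cor:converse} applies to any effectively enumerable family of converse proofs, whatever auxiliary variables and non-Shannon inequalities they use. We do not know the smallest library size for which Theorem~\ref{thm:main} holds, or whether Theorem~\ref{thm:lossless} holds for a fixed library size.
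\end{remark}

\section{Connections to Source Coding with Side Information}\label{sec:side}

\subsection{A Network with Five Decoders}

Let $Y=(A_1,B_1,\dots,A_5,B_5)$ have a rational pmf on a finite alphabet $\s Y$. An encoder observes $n$ iid copies $Y^n$ and sends one message to five decoders. Decoder $j$ also observes $B_j^n$, and it must recover $A_j^n$ with probability tending to one. Let $\Cs(Y)$ be the infimum of the achievable message rates. Clearly $\Cs(Y)\le\log|\s Y|$, and $\Cs(Y^m)=m\,\Cs(Y)$ when $m$ copies of $Y$ are treated as one letter. The following multi-letter expression is standard.

\begin{lemma}\label{lem:multi}
\begin{equation*}
\Cs(Y)=\inf\ \frac1n\Big(I(Z;Y^n)+\sum_{j=1}^5H(A_j^n|B_j^n,Z)\Big),
\end{equation*}
where the infimum is over all $n$ and all finite-valued $Z$ jointly distributed with $Y^n$.
\end{lemma}

\begin{IEEEproof}
For ``$\ge$'', let $Z$ be the message of a good code and apply Fano's inequality. For ``$\le$'', treat $Y^n$ as one letter. By the covering lemma, the encoder can describe a jointly typical $Z$-codeword at any rate above $I(Z;Y^n)$. For each $j$ it appends a random bin index of the $A_j$-sequence, at any rate above $H(A_j^n|B_j^n,Z)$. Decoder $j$ looks in that bin for the unique sequence that is jointly typical with the codeword and its side information.
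\end{IEEEproof}

\begin{theorem}\label{thm:five}
For no constant $K$ is there an algorithm that computes $\Cs(Y)$ to within $K$ bits for every $Y$.
\end{theorem}

\begin{IEEEproof}
Theorem~\ref{thm:five} is proved in Appendix~\ref{app:five}, using Section~\ref{sec:perm}.
\end{IEEEproof}

The entropy characterisation problem~\cite{CK} asks for the closure of the set of vectors
\begin{equation*}
\frac1n\big(H(Y^n|Z),\,H(F_1^n|Z),\dots,H(F_m^n|Z)\big),
\end{equation*}
taken over all $n$ and $Z$, where $F_1,\dots,F_m$ are the outputs of given memoryless channels with input $Y$. Choose the ten outputs $B_j$ and $(A_j,B_j)$. By Lemma~\ref{lem:multi}, $\Cs(Y)-H(Y)$ is the minimum of a fixed linear function on this set. Theorem~\ref{thm:five} therefore gives the following.

\begin{corollary}
For ten deterministic channels, no algorithm approximates the entropy characterisation region to a given accuracy in Hausdorff distance.
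\end{corollary}

\subsection{Embedding the Network in the Caching Problem}

The cache will play the part of the message, and the source delivered to user~2 will play the part of $B_j$. A caching code must serve every pair of requests, so we need to make the unwanted pairs harmless. Let $\kappa=\max\{1,\lceil\log|\s Y|\rceil\}$.

\begin{lemma}\label{lem:embed}
Given $Y$, one can compute a library and distortion functions of the restricted form in Theorem~\ref{thm:main}, and one can compute to any accuracy a number $R_0$, such that the following statements hold.
\begin{enumerate}[(i)]
\item If $C>\Cs(Y)$, then $\Rz\le R_0$.
\item If $C\le\kappa+1$ and $\Rz<R_0+5$, then $\Cs(Y)\le C+26$.
\end{enumerate}
The same is true for the form in Theorem~\ref{thm:lossless}.
\end{lemma}

\begin{IEEEproof}
Lemma~\ref{lem:embed} is proved in Appendix~\ref{app:embed}.
\end{IEEEproof}

\section{A Source That Tests Permutations}\label{sec:perm}

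\subsection{Preliminaries}

Let $\s F$ be the free group on a set $\s S$ of $k$ generators, which we also number $1,\dots,k$, and let $e$ be its identity. A \emph{finite action} $\sigma$ assigns a permutation of one finite set to each generator. We write $x\cdot w$ for the image of a point $x$ under a word $w\in\s F$, so that $x\cdot(vw)=(x\cdot v)\cdot w$.

\begin{definition}[\cite{BCLV}]
A \emph{subgroup test} $\s T$ is a rational pmf on finitely many challenges $(\s K,f)$. Here $\s K\subset\s F$ is finite, and $f$ maps subsets of $\s K$ to $\{0,1\}$. The value of a finite action $\sigma$ is
\begin{equation*}
\val(\s T,\sigma)=\E\,f\big(\{w\in\s K:\ x\cdot w=x\}\big),
\end{equation*}
where the challenge is drawn from $\s T$ and $x$ is an independent uniform point. The \emph{sofic value} $\sof(\s T)$ is the supremum of $\val(\s T,\sigma)$ over all finite actions.
\end{definition}

Bowen, Chapman, Lubotzky and Vidick showed that approximating the sofic value is as hard as the halting problem. We need only the following consequence.

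\begin{theorem}[\cite{BCLV,BCV}]\label{thm:BCLV}
There is no algorithm that, given a subgroup test $\s T$ and a rational $\epsilon>0$, computes $\sof(\s T)$ to within $\epsilon$.
\end{theorem}

We will observe fixed points through random colours. Fix integers $\rho\ge1$ and $c\ge k$, and let $\s W$ be the set of reduced words of length at most $\rho$. A \emph{colour} is an element of $\{0,1\}^c$. Given a finite action $\sigma$, give each point an independent uniform colour $G(x)$, pick a uniform point $x$, and let
\begin{equation*}
\nu_\sigma=\text{the law of }\big(G(x\cdot w)\big)_{w\in\s W}.
\end{equation*}

\subsection{The Source}

For $s\in\s S$ let $\s W_s=\{w\in\s W:sw\in\s W\}$, and put $b=k2^{c|\s W|}$. Choose injective maps $\lambda_s$ from $\s W_s$-tuples of colours to $[b]$, with pairwise disjoint ranges. For a tuple of colours $Q=(Q_w)_{w\in\s W}$, define
\begin{align*}
P_s&=\text{bit $s$ of }Q_e, & \Lambda_s&=\lambda_s\big((Q_{sw})_{w\in\s W_s}\big),\\
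P'_s&=\text{bit $s$ of }Q_{s^{-1}}, & \Lambda'_s&=\lambda_s\big((Q_{w})_{w\in\s W_s}\big).
\end{align*}
These definitions have the following purpose. If each point $x$ carries the tuple $(G(x\cdot w))_{w\in\s W}$, then
\begin{equation}\label{eq:transport}
(P'_s,\Lambda'_s)\text{ at the point }x\cdot s\quad\text{equals}\quad(P_s,\Lambda_s)\text{ at the point }x.
\end{equation}
Let $\s P$ be the set of pmfs $\nu$ of $Q$ under which every $Q_w$ is uniform and $\E\Lambda_s=\E\Lambda'_s$ for every $s$. It is a rational polytope, and by~\eqref{eq:transport} it contains every $\nu_\sigma$.

Take a rational $\nu\in\s P$. Let $Q\sim\nu$, and let $U=(U_s)_{s\in\s S}$ and $V=(V_s)_{s\in\s S}$ consist of uniform $b$-bit strings, independent of each other and of $Q$. For a vector of lengths $l=(l_s)_{s\in\s S}$, let $U[l]$ consist of the first $l_s$ bits of each $U_s$, and define $V[l]$ in the same way. The source $Y_\nu$ is given by the table
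\begin{equation*}
\begin{array}{c|l|l}
\text{decoder }j&\text{knows }B_j&\text{wants }A_j\\\hline
1&U&V\\
2&V&U\\
3&Q_e&Q\\
4&Q,\ U[bP]&V[bP']\\
5&Q,\ U[\Lambda]&V[\Lambda']
\end{array}
\end{equation*}
Thus $Y_\nu$ is equivalent to $(Q,U,V)$. Define
\begin{equation*}
\Cz(\nu)=H(Y_\nu)-H(U,Q_e)=kb+H(\nu)-c .
\end{equation*}
Decoders 1 and 3 alone require this rate: by Lemma~\ref{lem:multi} and the bound $H(Y_\nu^n|Z)\le H(U^n,Q_e^n)+H(V^n|U^n,Z)+H(Q^n|Q_e^n,Z)$, we have $\Cs(Y_\nu)\ge\Cz(\nu)$.

At rate $\Cz(\nu)$, decoders 1 and 2 make $U^n$ and $V^n$ equivalent given the message. Decoder 4 then says that a random half of the strings in $U^n$ determines half of the strings in $V^n$. We will show that this forces the equivalence to match strings one to one. Decoder 5 forces the matching to preserve the lengths $\Lambda$, and hence the colours that they encode.

\subsection{Result}

From now on, $O(\cdot)$ hides a factor that can be computed from $(k,\rho,c)$. It does not depend on $\nu$, $\sigma$ or the blocklength. Each such factor arises from finitely many explicit estimates in the appendices.

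\begin{proposition}[Achievability]\label{prop:ach}
Let $0<\eta\le1/4$. If $\tv(\nu,\nu_\sigma)\le\eta$ for some finite action $\sigma$, then
\begin{equation*}
\Cs(Y_\nu)\le\Cz(\nu)+O(\sqrt\eta).
\end{equation*}
\end{proposition}

\begin{proposition}[Converse]\label{prop:conv}
Let $0<\gamma\le1/16$. If $\Cs(Y_\nu)<\Cz(\nu)+\gamma$, then there is a convex combination $\bar\nu$ of laws $\nu_\sigma$ of finite actions such that
\begin{equation*}
\tv(\nu,\bar\nu)=O(\gamma^{1/8}).
\end{equation*}
\end{proposition}

\begin{IEEEproof}
Propositions~\ref{prop:ach} and~\ref{prop:conv} are proved in Appendices~\ref{app:ach} and~\ref{app:conv} respectively.
\end{IEEEproof}

\section{Examples}\label{sec:examples}

Take $k=\rho=1$, so that $Q=(Q_{s^{-1}},Q_e,Q_s)$.

\subsection{Identical Colours}
Suppose that the three colours are equal. Then $\nu=\nu_\sigma$ for the action on one point, and $\Cz(\nu)=b$. Sending $U\oplus V$ in each time slot satisfies all five decoders.

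\subsection{Independent Colours}
Suppose that the three colours are independent. Then $\nu=\nu_\sigma$ for a cycle on three points, and Proposition~\ref{prop:ach} gives $\Cs(Y_\nu)=b+2c$. The encoder spends $2c$ bits per slot to name an arrangement of the slots in cycles of length three. It chooses the arrangement so that, in almost every slot $x$, the colours $Q_s$ and $Q_{s^{-1}}$ are the colours $Q_e$ of the next and previous slots. It spends the other $b$ bits on the sum of $U$ in slot $x$ and $V$ in the next slot.

For general $\nu$, the cycle is replaced by a finite action whose statistics are close to $\nu$. Theorem~\ref{thm:BCLV} implies that there is no computable bound on how large this action must be.

\appendices

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:lossless} and Corollary~\ref{cor:converse}}\label{app:main}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:lossless}}

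Suppose that such an algorithm exists. Given $Y$, build the library of Lemma~\ref{lem:embed}. For $C=0,1,\dots,\kappa+1$, estimate $\Rz-R_0$ to within $2$. Output the smallest $C$ whose estimate is at most $2$.

By Lemma~\ref{lem:embed}(i), $C=\lfloor\Cs(Y)\rfloor+1$ qualifies. Every qualifying $C$ has $\Rz\le R_0+4$, and so $C\ge\Cs(Y)-26$ by Lemma~\ref{lem:embed}(ii). The output is therefore within $26$ bits of $\Cs(Y)$, which contradicts Theorem~\ref{thm:five}. \qed

\subsection{Proof of Corollary~\ref{cor:converse}}

Take a code with cache rate $C'$, delivery rate $R'$ and all expected distortions at most a rational $p\le1/2$. Use it on many blocks. Move any excess cache bits into the delivery message, and append for each user the positions with nonzero distortion and the source symbols there. This gives
\begin{equation*}
\Rz\le R'+\max\{0,C'-C\}+2\big(h(p)+p\log|\s X|\big).
\end{equation*}
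The right side is computable, and its infimum over all codes and $p$ is $\Rz$. Hence an algorithm can print upper bounds that converge to $\Rz$.

Suppose that the given algorithm always eventually printed a lower bound larger than $\Rz-1$. We could run both algorithms until an upper and a lower bound differ by less than $2$, and output their midpoint. This contradicts Theorem~\ref{thm:main} or~\ref{thm:lossless}. \qed

\section{Proof of Theorem~\ref{thm:five}}\label{app:five}

Suppose that $\Cs$ can be computed to within $K$. Applying the algorithm to $Y^m$ computes $\Cs(Y)$ to within $K/m$, and so to any accuracy. We use this to approximate $\sof(\s T)$.

Given $\s T$ and $\epsilon$, choose $\rho$ so that $\s W$ contains every word of every challenge. Then choose $c\ge k$ with $|\s W|2^{-c}\le\epsilon$. For $\nu\in\s P$ let
\begin{equation*}
v(\nu)=\E\,f\big(\{w\in\s K:\ Q_w=Q_e\}\big),
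\end{equation*}
where $Q\sim\nu$ is independent of the challenge. This function is linear, and $|v(\nu)-v(\nu')|\le\tv(\nu,\nu')$. Two distinct points receive the same colour with probability $2^{-c}$, so
\begin{equation}\label{eq:vval}
|v(\nu_\sigma)-\val(\s T,\sigma)|\le\epsilon\quad\text{for every finite action }\sigma.
\end{equation}

Compute a rational $\gamma\in(0,1/16]$ for which the bound in Proposition~\ref{prop:conv} is at most $\epsilon$. Compute a rational $\eta\in(0,\min\{\epsilon,1/4\}]$ for which the error term in Proposition~\ref{prop:ach} is at most $\gamma/4$. Compute a finite set of rational points of $\s P$ that comes within $\eta$ of every point of $\s P$. (Convex combinations of the vertices, with a large common denominator, will do.)

For each $\nu$ in this set, estimate $\Cs(Y_\nu)-\Cz(\nu)$ to within $\gamma/4$. Keep $\nu$ if the estimate is at most $\gamma/2$. Output the largest $v(\nu)$ among those kept.

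Every kept $\nu$ has $\Cs(Y_\nu)<\Cz(\nu)+\gamma$. Proposition~\ref{prop:conv} and~\eqref{eq:vval} then give $v(\nu)\le\sof(\s T)+2\epsilon$. Conversely, for each $\sigma$ the set contains some $\nu$ within $\eta$ of $\nu_\sigma$. This $\nu$ is kept by Proposition~\ref{prop:ach}, and $v(\nu)\ge\val(\s T,\sigma)-2\epsilon$. The output is thus within $2\epsilon$ of $\sof(\s T)$, which contradicts Theorem~\ref{thm:BCLV}. \qed

\section{Proof of Lemma~\ref{lem:embed}}\label{app:embed}

In both constructions, $B'_j$ has the law of $B_j$. All newly introduced variables are independent of each other and of $Y$.

\subsection{Ten Sources}

Compute an integer $t$ such that $p=(\kappa+9)/t$ satisfies $p\le1/2$ and $h(p)+p\kappa\le1/10$. Let $T_1,\dots,T_5$ be uniform $t$-bit strings, which we call tokens. For $j\in[5]$ let
\begin{equation*}
X_j=(A_j,T_j)\quad\text{and}\quad X_{5+j}=\big(B_j,\ (B'_{j'},T_{j'})_{j'\ne j}\big).
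\end{equation*}
Let $\s L_1=\{1,\dots,5\}$ and $\s L_2=\{6,\dots,10\}$. User~2 has Hamming distortion. On request $j$, user~1's reconstruction alphabet is the disjoint union of the alphabets of $A_j$ and $T_j$. Its distortion is zero if it outputs the correct $A_j$ or the correct $T_j$, and one otherwise. Every source of user~2 has entropy
\begin{equation*}
R_0=4t+\sum_{j=1}^5H(B_j).
\end{equation*}

\emph{Statement (i):} Cache the message of a good five-decoder code. On requests $(j',5+j)$, send $X_{5+j}^n$ at a rate approaching $R_0$. If $j'\ne j$, user~1 outputs the tokens $T_{j'}^n$. If $j'=j$, it runs decoder $j$.

\emph{Statement (ii):} Take a sequence of codes that achieves delivery rate $R_0+5$. Fix the requests $(j,5+j)$, and write $W=X_{5+j}^n$. By~\eqref{eq:fano}, $H(W|M)=o(n)$, and so
\begin{equation}\label{eq:spare}
H(M|W)=H(M)-H(W)+H(W|M)\le5n+o(n).
\end{equation}
Let $\hat X^n$ be user~1's output, and let $\alpha$ be the expected fraction of slots in which it is the correct token. Then
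\begin{equation*}
n(\alpha t-1)\step{(a)}{\le}I(T_j^n;\hat X^n)\step{(b)}{\le}I(T_j^n;M,Z|W)\le H(M|W)+H(Z)\le n(C+5)+o(n),
\end{equation*}
where (a) applies Fano's inequality in each slot to the independent tokens, and (b) holds because $T_j^n$ is independent of $W$. Hence $\alpha\le(\kappa+8)/t$ for large $n$.

The distortion tends to zero, so for large $n$ the output differs from $A_j^n$ in an expected fraction at most $p$ of the slots. By~\eqref{eq:fano} and~\eqref{eq:spare},
\begin{equation*}
H(A_j^n|W,Z)\le H(M|W)+H(A_j^n|M,Z)\le5.1n+o(n).
\end{equation*}
Let $Z^*$ consist of $Z$ and all the sequences $T_{j'}^n$ and $(B'_{j'})^n$. Then $I(Z^*;Y^n)\le H(Z)$, and $(B_j^n,Z^*)$ determines $(W,Z)$ for every $j$. Lemma~\ref{lem:multi} gives $\Cs(Y)\le C+25.5$. \qed

\subsection{Lossless Reconstruction at Both Users}

Let $r=\kappa+1$. For $u\in[5r]$, let $j(u)\in[5]$ be congruent to $u$ modulo $5$, and let $T_u$ and $T'_u$ be uniform strings of $u\kappa$ bits. Put
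\begin{equation*}
X_u=(A_{j(u)},T_u)\quad\text{and}\quad
X_{5r+u}=\big(B_{j(u)},\ (B'_{j})_{j\ne j(u)},\ (T_v)_{v>u},\ (T'_v)_{v<u}\big).
\end{equation*}
User~1 requests one of the first $5r$ sources, and user~2 one of the last $5r$. The number $R_0=H(X_{5r+u})+u\kappa$ does not depend on $u$.

\emph{Statement (i):} Cache the message of a good five-decoder code. On requests $(v,5r+u)$, send $X_{5r+u}^n$ and at most $u\kappa$ further bits per slot. If $v=u$, these bits are $T_u$, and user~1 runs decoder $j(u)$. If $v>u$, they are $A_{j(v)}$. If $v<u$, they are all of $X_v$, which takes at most $\kappa+v\kappa\le u\kappa$ bits.

\emph{Statement (ii):} Take a sequence of codes that achieves delivery rate $R_0+5$. Fix the requests $(u,5r+u)$, and write $j=j(u)$ and $W=X_{5r+u}^n$. As in~\eqref{eq:spare}, $H(M|W)\le n(u\kappa+5)+o(n)$. By~\eqref{eq:fano},
\begin{equation*}
H(A_j^n,T_u^n|W,Z)\le n(u\kappa+5)+o(n).
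\end{equation*}
Let $\Xi$ consist of all the primed sequences, and let $Z^*=(Z,\Xi,T_1^n,\dots,T_{5r}^n)$. Then
\begin{align*}
H(A_j^n|B_j^n,Z^*)&\le H(A_j^n|B_j^n,Z,\Xi,T_{>u}^n)\\
&\step{(a)}{\le}H(A_j^n,T_u^n|W,Z)-H(T_u^n|Y^n,Z,\Xi,T_{>u}^n)\\
&\step{(b)}{\le}5n+I(T_u^n;Z|Y^n,\Xi,T_{>u}^n)+o(n),
\end{align*}
where (a) uses the chain rule and the fact that $(B_j^n,\Xi,T^n_{>u})$ determines $W$, and (b) uses $H(T_u^n|Y^n,\Xi,T^n_{>u})=nu\kappa$.

By the chain rule, the mutual informations in the last line sum over $u$ to at most $H(Z)$. Split $[5r]$ into $r$ groups of five consecutive indices. In some group they sum to at most $H(Z)/r$. Since $I(Z^*;Y^n)\le H(Z)$, Lemma~\ref{lem:multi} gives $\Cs(Y)\le C+25+C/r\le C+26$. \qed

\section{Proof of Proposition~\ref{prop:ach}}\label{app:ach}

We construct a variable $Z$ for Lemma~\ref{lem:multi}. Write $Q(x)$, $U_{x,s}$, $P_{x,s}$ and so on for the values in slot $x$.

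\subsection{Matching the Slots to an Action}

Let $\s V$ be a disjoint union of many copies of the action $\sigma$, and let $n=|\s V|$. Colour $\s V$ uniformly at random by $G^\circ$, independently of the source, and put $Q^\circ(y)=(G^\circ(y\cdot w))_{w\in\s W}$. Choose $\tau$ uniformly among the bijections $[n]\to\s V$ that minimise the size of
\begin{equation*}
\s E=\{x\in[n]:\ Q(x)\ne Q^\circ(\tau(x))\}.
\end{equation*}
The minimum is $n$ times the total variation distance between the empirical distributions of $Q$ and $Q^\circ$. By the law of large numbers, these converge to $\nu$ and $\nu_\sigma$. We may therefore take $n$ so large that $\E|\s E|\le2\eta n$.

The law of $Q^n$ is invariant under permutations of the slots. Hence $\tau$ is uniform given $G^\circ$, and so $\tau$ is independent of $G^\circ$. Define an action on the slots by $\tau(x\cdot s)=\tau(x)\cdot s$, and let $G^*(x)=G^\circ(\tau(x))$. Then $G^*$ is a uniform colouring that is independent of $\tau$, and
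\begin{equation}\label{eq:planted}
Q(x)=Q^*(x):=\big(G^*(x\cdot w)\big)_{w\in\s W}\quad\text{for all }x\notin\s E.
\end{equation}
Let $\Gamma$ consist of $\s E$ and the values of $Q$ and $Q^*$ on $\s E$. Then
\begin{equation*}
H(\Gamma)\le n\big(h(2\eta)+4\eta c|\s W|\big)=O(\sqrt\eta)\,n.
\end{equation*}

\subsection{The Auxiliary Variable}

Let $Z$ consist of $\tau$ and the $nk$ strings $U_{x,s}\oplus V_{x\cdot s,s}$. Since $(\tau,Q^n)$ is independent of $(U^n,V^n)$,
\begin{equation*}
I(Z;Y_\nu^n)\le nkb+nH(\nu)-H(Q^n|\tau)
\step{(a)}{\le}nkb+nH(\nu)-H(G^*|\tau)+H(\Gamma)=n\,\Cz(\nu)+O(\sqrt\eta)\,n,
\end{equation*}
where (a) holds because $(Q^n,\Gamma)$ determines $G^*$.

Decoders 1 and 2 recover their sequences from $Z$ and their side information. Given $\Gamma$ as well, decoder 3 recovers $G^*$ and then $Q^n$, by~\eqref{eq:planted}.

Now consider decoders 4 and 5. If neither $x$ nor $x\cdot s$ is in $\s E$, then~\eqref{eq:transport} gives $P'_{x\cdot s,s}=P_{x,s}$ and $\Lambda'_{x\cdot s,s}=\Lambda_{x,s}$. The wanted prefix of $V_{x\cdot s,s}$ then follows from $Z$ and the known prefix of $U_{x,s}$. At most $2k|\s E|$ pairs $(x,s)$ remain. Thus, for every $j$,
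\begin{equation*}
H(A_j^n|B_j^n,Z)\le H(\Gamma)+2kb\,\E|\s E|=O(\sqrt\eta)\,n,
\end{equation*}
and Lemma~\ref{lem:multi} completes the proof. \qed

\section{Proof of Proposition~\ref{prop:conv}}\label{app:conv}

\subsection{Proof Setup and Outline}

By the definition of $\Cs$ and Fano's inequality, there are a blocklength $n$ and a message $Z$ with
\begin{equation}\label{eq:code}
H(Z)\le n(\Cz(\nu)+\gamma)\quad\text{and}\quad H(A_j^n|B_j^n,Z)\le n\gamma,\quad j\in[5].
\end{equation}
In this appendix $U$, $V$ and $Q$ denote the whole sequences, and $G=Q_e^n$. Let $\s I=[n]\times\s S$, and call its elements \emph{blocks}. Each of $U$ and $V$ has one $b$-bit string per block, and $P,P',\Lambda,\Lambda'$ are vectors indexed by $\s I$. A \emph{length vector} is an element $l\in\{0,\dots,b\}^{\s I}$, and $|l|=\sum_il_i$. Put
\begin{equation*}
\Theta=(Z,U,V)\quad\text{and}\quad\beta=\gamma^{1/4}.
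\end{equation*}

We will fix $\Theta$ and resample the colours. This shows first that $P'$ is close to $P\circ\varphi$, for a map $\varphi:\s I\to\s I$ that depends only on $\Theta$. We then show that $\varphi$ is nearly a bijection that carries $\Lambda'$ to $\Lambda$. The required action is read off from $\varphi$.

We begin with three consequences of~\eqref{eq:code}. The bound on $H(Z)$ and decoders 1 and 3 give
\begin{equation*}
H(U,G)-n\gamma\le H(Q,U,V|Z)\le H(U,G|Z)+2n\gamma,
\end{equation*}
so that $I(Z;U,G)\le3n\gamma$. Decoder 2 gives $H(V|Z)\ge H(U|Z)-n\gamma$. Therefore
\begin{equation}\label{eq:uniform}
\min\{H(U|Z),H(V|Z)\}\ge b|\s I|-4n\gamma .
\end{equation}
Since $G$ is independent of $U$, we also have
\begin{equation}\label{eq:indep}
I(G;\Theta)\le I(G;Z|U)+H(V|U,Z)\le4n\gamma .
\end{equation}

\subsection{Resampling the Colours}

Marton's inequality~\cite{Marton} states that any pmf $p$ and any product pmf $q$ on sequences of length $n$ have a coupling under which the expected number of differing coordinates is at most $\sqrt{nD(p\|q)}$. Apply it for each value of $\Theta$, with $p$ the conditional law of $G$ and $q$ uniform. By~\eqref{eq:indep} and Jensen's inequality, we can adjoin a uniform colouring $\tilde G$ that is \emph{exactly} independent of $\Theta$ and satisfies
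\begin{equation}\label{eq:close}
\E\,\big|\{x:G(x)\ne\tilde G(x)\}\big|\le2n\sqrt\gamma .
\end{equation}
By~\eqref{eq:fano} and decoder 3,
\begin{equation}\label{eq:light}
H(Q|\tilde G,Z)\le H(G|\tilde G)+H(Q|G,Z)=O(\beta)\,n .
\end{equation}
Let $\tilde P_{x,s}$ be bit $s$ of $\tilde G(x)$. By~\eqref{eq:close}, $P$ and $\tilde P$ differ in $O(\beta)n$ blocks on average.

Call a random colouring $\tilde G^a$ a \emph{seed} if it is uniform and independent of $\Theta$. Given a seed, draw a \emph{sample} $Q^a$ from the conditional law of $Q$ given $(\Theta,\tilde G)$, evaluated at $(\Theta,\tilde G^a)$, using fresh randomness. Then $(\Theta,\tilde G^a,Q^a)$ has the same law as $(\Theta,\tilde G,Q)$. In particular,~\eqref{eq:close},~\eqref{eq:light} and the decoding constraints hold for every sample. Different seeds may depend on each other. We write $\tilde P^a$, $P^a$ and $P'^a$ for the corresponding vectors.

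\subsection{Overlaps Are Preserved}

For three length vectors $\bs l=(l^1,l^2,l^3)$ and a function $\Psi:\{0,1\}^3\to[-1,1]$, let
\begin{equation*}
N_\Psi(\bs l)=\sum_{i\in\s I}\sum_{t=1}^b\Psi\big(\ind{t\le l_i^1},\ind{t\le l_i^2},\ind{t\le l_i^3}\big).
\end{equation*}

\begin{lemma}\label{lem:overlap}
Let $J$ be a finite-valued random variable with $I(J;U,V|Z)\le n\zeta$. For $a\in[3]$, let $l^a$ and $m^a$ be length vectors determined by $J$ such that
\begin{equation}\label{eq:matched}
\E|l^a|=\E|m^a|\quad\text{and}\quad H\big(V[m^a]\,\big|\,U[l^a],J,Z\big)\le n\gamma .
\end{equation}
Then $|\E N_\Psi(\bs l)-\E N_\Psi(\bs m)|=O(\zeta+\gamma)\,n$ for every $\Psi$.
\end{lemma}

\begin{IEEEproof}
Let $\zeta'=\zeta+4\gamma$. By~\eqref{eq:uniform}, $H(U|J,Z)\ge b|\s I|-n\zeta'$. If $l$ is determined by $J$, then the bits of $U$ outside $U[l]$ have conditional entropy at most $b|\s I|-\E|l|$. Hence
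\begin{equation}\label{eq:count}
\E|l|-n\zeta'\le H(U[l]\,|J,Z)\le\E|l| ,
\end{equation}
and the same holds for $V$. Together with~\eqref{eq:matched}, this gives the reverse bound
\begin{equation*}
H(U[l^a]\,|V[m^a],J,Z)=H(U[l^a]\,|J,Z)-H(V[m^a]\,|J,Z)+H(V[m^a]\,|U[l^a],J,Z)\le n(\zeta'+\gamma).
\end{equation*}
For a nonempty $\s A\subseteq[3]$, let $l^{\s A}$ and $m^{\s A}$ be the coordinatewise maxima over $a\in\s A$. Given $J$, the variable $U[l^{\s A}]$ is equivalent to $(U[l^a])_{a\in\s A}$, and similarly for $V$. Therefore
\begin{equation*}
\big|H(U[l^{\s A}]\,|J,Z)-H(V[m^{\s A}]\,|J,Z)\big|\le3n(\zeta'+\gamma).
\end{equation*}
By~\eqref{eq:count}, $\E|l^{\s A}|$ and $\E|m^{\s A}|$ differ by at most $4n(\zeta'+\gamma)$. This is the claim when $\Psi$ is the logical OR of the coordinates in $\s A$. These seven functions and the constant function form a basis of the functions on $\{0,1\}^3$. The general claim follows by linearity.
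\end{IEEEproof}

Three kinds of pair satisfy~\eqref{eq:matched}, provided that $J$ contains the relevant sample. They are the pair of all-$b$ vectors, by decoder 1; the pair $(bP^a,bP'^a)$, by decoder 4; and the pair $(\Lambda,\Lambda')$, by decoder 5. The equalities of expectations hold because $\nu\in\s P$.

\subsection{Each Block of $P'$ Copies One Block of $P$}

\begin{lemma}\label{lem:dictator}
There is a map $\varphi:\s I\to\s I$, determined by $\Theta$, such that
\begin{equation*}
\E\,\big|\{i\in\s I:\ P'_i\ne\tilde P_{\varphi(i)}\}\big|=O(\beta)\,n .
\end{equation*}
\end{lemma}

\begin{IEEEproof}
Let $\tilde P^1$ and $\tilde P^2$ be independent and uniform on $\{0,1\}^{\s I}$. Let $\tilde P^3=\tilde P^1\oplus\tilde P^2\oplus N$, where $N$ has independent Bernoulli$(1/4)$ entries. Complete the three vectors to colourings with independent uniform bits. All of these choices are independent of $\Theta$, so we obtain three seeds. Let $J$ consist of the seeds and their samples. By~\eqref{eq:light},
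\begin{equation*}
I(J;U,V|Z)\le\sum_{a=1}^3H(Q^a|\tilde G^a,Z)=O(\beta)\,n .
\end{equation*}
Apply Lemma~\ref{lem:overlap} to the pairs $(bP^a,bP'^a)$, first with $\Psi(y)=(-1)^{y_1+y_2+y_3}$ and then with $\Psi(y)=(-1)^{y_1+y_2}$. Replacing each $P^a$ by $\tilde P^a$ costs $O(\beta)n$. Since $\E(-1)^{N_i}=1/2$, we obtain
\begin{equation}\label{eq:tests}
\E\sum_{i\in\s I}(-1)^{P'^1_i+P'^2_i+P'^3_i}\ge\frac{|\s I|}2-O(\beta)\,n
\quad\text{and}\quad
\E\sum_{i\in\s I}(-1)^{P'^1_i+P'^2_i}\le O(\beta)\,n .
\end{equation}

For each value of $\Theta$ and each block $i$, define
\begin{equation*}
g_i(p)=\E\big[(-1)^{P'_i}\,\big|\,\Theta,\ \tilde P=p\big],\qquad p\in\{0,1\}^{\s I}.
\end{equation*}
Write $g_i(p)=\sum_{\s B\subseteq\s I}\hat g_i(\s B)(-1)^{\sum_{i'\in\s B}p_{i'}}$. By Parseval's identity, $\sum_{\s B}\hat g_i(\s B)^2\le1$. The three samples are independent given $(\Theta,\tilde P^1,\tilde P^2,\tilde P^3)$. Orthogonality of the characters then gives
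\begin{equation*}
\E\big[(-1)^{P'^1_i+P'^2_i+P'^3_i}\big|\Theta\big]=\sum_{\s B}2^{-|\s B|}\hat g_i(\s B)^3
\quad\text{and}\quad
\E\big[(-1)^{P'^1_i+P'^2_i}\big|\Theta\big]=\hat g_i(\emptyset)^2 .
\end{equation*}
Let $\varphi(i)$ be the first block $i'$ that maximises $\hat g_i(\{i'\})$, and let $\mu_i\in[-1,1]$ be the maximum. Every nonempty $\s B$ has $2^{-|\s B|}\hat g_i(\s B)\le\frac12\max\{\frac12,\mu_i\}$, so
\begin{equation*}
\sum_{\s B}2^{-|\s B|}\hat g_i(\s B)^3\le\hat g_i(\emptyset)^2+\tfrac12\max\{\tfrac12,\mu_i\}.
\end{equation*}
By~\eqref{eq:tests}, $\E\sum_i(1-\max\{\frac12,\mu_i\})=O(\beta)n$. The lemma follows because
\begin{equation*}
\Pr\big[P'_i\ne\tilde P_{\varphi(i)}\,\big|\,\Theta\big]=\frac{1-\mu_i}2\le2\big(1-\max\{\tfrac12,\mu_i\}\big).
\end{equation*}
\end{IEEEproof}

\subsection{The Map $\varphi$ Preserves Lengths}

Lemma~\ref{lem:dictator} concerns uniformly random sets of blocks, whereas $\Lambda$ is structured and may depend on $\Theta$. We bridge the two with a pair of seeds whose sum is slightly biased towards the blocks where $\varphi$ fails. The bias reveals information of second order, but it detects the failure to first order.

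\begin{lemma}\label{lem:lengths}
Let $(l,m)$ be either the pair of all-$b$ vectors or the pair $(\Lambda,\Lambda')$, and let
\begin{equation*}
d_i=l_i-\sum_{i':\ \varphi(i')=i}m_{i'} .
\end{equation*}
Then $\E\sum_{i\in\s I}|d_i|=O(\sqrt\beta)\,n$.
\end{lemma}

\begin{IEEEproof}
Let $\xi=\sqrt\beta$. Given $(\Theta,\tilde G,Q)$, draw independent bits $F_i$ with mean $(1+\xi\operatorname{sgn}d_i)/2$. Let $\tilde P^1$ be uniform and independent of everything so far, and let $\tilde P^2=\tilde P^1\oplus F$. Complete both vectors to colourings with independent uniform bits. Each colouring, taken alone, is uniform and independent of $\Theta$, so both are seeds. Let
\begin{equation*}
J=(\tilde G,Q,F,\tilde G^1,\tilde G^2,Q^1,Q^2).
\end{equation*}
Then
\begin{align*}
I(J;U,V|Z)&\step{(a)}{\le}H(Q|\tilde G,Z)+I(F;U,V|\tilde G,Q,Z)+\sum_{a=1}^2H(Q^a|\tilde G^a,Z)\\
&\step{(b)}{\le}O(\beta)\,n+|\s I|\Big(1-h\Big(\frac{1+\xi}2\Big)\Big)
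\step{(c)}{=}O(\beta)\,n .
\end{align*}
Step (a) uses the chain rule: $\tilde G$ is independent of $\Theta$, and the two seeds are made from $F$ and fresh randomness. Step (b) uses~\eqref{eq:light} and the conditional independence of the bits $F_i$. Step (c) uses $1-h((1+\xi)/2)\le\xi^2=\beta$.

Apply Lemma~\ref{lem:overlap} to the pairs $(l,m)$, $(bP^1,bP'^1)$ and $(bP^2,bP'^2)$, with $\Psi(y)=y_1(y_2\oplus y_3)$. This gives
\begin{equation*}
\Big|\E\sum_il_i\,(P^1_i\oplus P^2_i)-\E\sum_im_i\,(P'^1_i\oplus P'^2_i)\Big|=O(\beta)\,n .
\end{equation*}
By~\eqref{eq:close}, we may replace $P_i^1\oplus P_i^2$ by $F_i$. Lemma~\ref{lem:dictator} applies to each sample separately, so we may replace $P'^1_i\oplus P'^2_i$ by $F_{\varphi(i)}$. Each replacement costs $O(\beta)n$. Therefore
\begin{equation*}
O(\beta)\,n\ge\E\sum_id_iF_i=\frac12\,\E\sum_id_i+\frac\xi2\,\E\sum_i|d_i|=\frac\xi2\,\E\sum_i|d_i| ,
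\end{equation*}
where the last step uses $\E\sum_id_i=\E|l|-\E|m|=0$. Divide by $\xi/2$.
\end{IEEEproof}

\subsection{Completing the Proof}

Call a block $i$ \emph{good} if it has exactly one preimage $i'$ under $\varphi$, and $\Lambda'_{i'}=\Lambda_i$. A block that is not good has $|d_i|\ge1$ for one of the two pairs in Lemma~\ref{lem:lengths}. The number $K_{\text{bad}}$ of such blocks therefore satisfies
\begin{equation*}
\E K_{\text{bad}}=O(\gamma^{1/8})\,n .
\end{equation*}

For each generator $s$, set $x\cdot s=y$ whenever $(x,s)$ has exactly one preimage under $\varphi$ and that preimage has the form $(y,s)$. This partial map on $[n]$ is injective, because $\varphi$ is a function. Extend it to a permutation by a fixed rule. We obtain a finite action $\sigma(\Theta)$ on $[n]$ that depends only on $\Theta$.

Let $(x,s)$ be good, with preimage $(y,s')$. The maps $\lambda_s$ have disjoint ranges, so $\Lambda'_{y,s'}=\Lambda_{x,s}$ implies $s'=s$, and hence $y=x\cdot s$. Since $\lambda_s$ is injective,
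\begin{equation}\label{eq:consistent}
Q_{sw}(x)=Q_w(x\cdot s)\quad\text{for all }w\in\s W_s .
\end{equation}

We claim that for each $w\in\s W$, the identity $Q_w(x)=G(x\cdot w)$ fails for at most $|w|K_{\text{bad}}$ slots, where $|w|$ is the length of $w$. This is clear for $w=e$, and we proceed by induction. If $w=sw'$ is reduced, then $w'\in\s W_s$, and~\eqref{eq:consistent} gives $Q_w(x)=Q_{w'}(x\cdot s)$ whenever $(x,s)$ is good. If $w=s^{-1}w'$ is reduced, then $w\in\s W_s$, and~\eqref{eq:consistent} gives $Q_w(x)=Q_{w'}(x\cdot s^{-1})$ whenever $(x\cdot s^{-1},s)$ is good. In each case at most $K_{\text{bad}}$ further slots are lost, which proves the claim.

Finally, let $x$ be a uniform slot, independent of everything else. The claim and~\eqref{eq:close} give
\begin{equation*}
\Pr\Big[Q(x)\ne\big(\tilde G(x\cdot w)\big)_{w\in\s W}\Big]
\le|\s W|\Big(\frac{\rho\,\E K_{\text{bad}}}n+2\sqrt\gamma\Big)=O(\gamma^{1/8}).
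\end{equation*}
The tuple $Q(x)$ has law $\nu$. The colouring $\tilde G$ is uniform and independent of $\Theta$, so the other tuple has law $\bar\nu=\E\,\nu_{\sigma(\Theta)}$. Hence $\tv(\nu,\bar\nu)=O(\gamma^{1/8})$. \qed

\end{document}
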